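\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theo]{Remark}
\newcommand{\R}{{\bf R}}
\newcommand{\C}{{\bf C}}
\newcommand{\cO}{{\cal O}}
\newcommand{\cK}{{\cal K}}
\newcommand{\cL}{{\cal L}}
\newcommand{\cT}{{\cal T}}
\newcommand{\cB}{{\cal B}}
\newcommand{\cA}{{\cal A}}
\newcommand{\supp}{\operatorname{supp}}
\title{A fractal Weyl law for the resonances of operators with small random perturbations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider a semiclassical Schr\"odinger operator in the plane whose trapped set at energy $E$ is hyperbolic, transitive and of dimension $1+2\nu$. We add a self-adjoint random perturbation, local in phase space, whose size is an arbitrarily high power of $h$. With probability very close to 1, the number of resonances within distance $Rh$ of $E$ then lies between $h^{-\nu+\epsilon}$ and $h^{-\nu-\epsilon}$, when $R$ is large enough. This establishes the exponent in the fractal Weyl law for such perturbations.

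\medskip
\centerline{\bf R\'esum\'e}
Pour un op\'erateur de Schr\"odinger semi-classique dans le plan, dont l'ensemble capt\'e est hyperbolique et transitif, nous montrons qu'apr\`es une petite perturbation al\'eatoire le nombre de r\'esonances cro\^{\i}t avec l'exposant pr\'edit par la loi de Weyl fractale.
\end{abstract}

\tableofcontents

\section{Introduction}\label{int}

In \cite{Sj2}, which continues \cite{HaSj}, J.~Sj\"ostrand showed that a polynomially small random perturbation forces the eigenvalues of a non-self-adjoint operator to obey Weyl's law. Our goal is to apply that method to a problem where the expected number of eigenvalues is a fractional power of $h$: the lower bound in the fractal Weyl law for chaotic scattering.

On $\R^n$, $n\ge2$, let
\begin{equation}\label{int.1}
P=-h^2\Delta+V(x),\qquad V\in C_0^\infty(\R^n;\R).
\end{equation}
Put $p(x,\xi)=\xi^2+V(x)$ and $\Phi^t=\exp tH_p$. We fix $E>0$ and assume throughout that $dp\ne0$ on $p^{-1}(E)$ and that the compact set
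$$K=\{\rho\in p^{-1}(E);\ \Phi^t\rho\hbox{ is bounded for }t\in\R\}$$
is non-empty. We write its upper Minkowski dimension as $1+2\nu$. The set $K$ is called hyperbolic if there is a continuous invariant splitting $T_\rho p^{-1}(E)=\R H_p\oplus E^u_\rho\oplus E^s_\rho$ over $K$, with
\begin{equation}\label{int.2}
\|d\Phi^t|_{E^s_\rho}\|+\|d\Phi^{-t}|_{E^u_\rho}\|\le Ce^{-t/C},\qquad t\ge0.
\end{equation}
The standard example is a potential with three bumps \cite{Sj1,Li}.

When $K$ is hyperbolic, Sj\"ostrand and Zworski \cite{SjZw2}, refining \cite{Sj1}, proved that for every $R$ the number of resonances of $P$ in the disc $D(E,Rh)$ is $\cO(h^{-\nu-\epsilon})$, with $\epsilon=0$ if $K$ has pure dimension. There are analogous bounds for hyperbolic manifolds and for obstacles \cite{GLZ,DaDy,NSZ}. The fractal Weyl conjecture says that $h^{-\nu}$ is the true order of magnitude when $R$ is large. It is supported by numerical computations \cite{Li,LSZ,GLZ}; see the surveys \cite{No,Zw}.

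Much less is known about lower bounds. The law holds for a solvable matrix model, the Walsh quantized baker's map \cite{NoZw}. For hyperbolic surfaces and obstacles, trace formulae give lower bounds in strips \cite{GuZw,Pe,JaNa}, but after rescaling they provide on average at most about one resonance per energy interval of length $h$. The generic lower bounds of \cite{Ch,Sj3,DiNg,Cu} concern the exponent $n$ and much larger regions. To our knowledge, no lower bound by a positive power of $1/h$ in $D(E,Rh)$ has been obtained for a fractal trapped set of \eqref{int.1}, even after a generic perturbation.

We now describe the perturbation. The coherent state at $\rho=(x_\rho,\xi_\rho)$ is
$$\phi_\rho(x)=(\pi h)^{-n/4}e^{i(x-x_\rho/2)\cdot\xi_\rho/h}e^{-(x-x_\rho)^2/(2h)}.$$
Let $\Omega\Subset\R^{2n}$ be any open set containing $K$, for instance a large ball, and let $\chi\in C_0^\infty(\R^n;[0,1])$ be equal to 1 near the $x$-projection of $\overline\Omega$. Put $\Lambda_h=\Omega\cap\sqrt h\,{\bf Z}^{2n}$, $e_a=\chi\phi_a$, and
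\begin{equation}\label{int.3}
P_\alpha=P+\delta Q_\alpha,\qquad Q_\alpha u=\sum_{a\in\Lambda_h}\alpha_a\,(u|e_a)\,e_a,\qquad \delta=h^L.
\end{equation}
Here $L\ge2$ is fixed and as large as we like. The $\alpha_a$ are independent random variables with values in $[-1,1]$, whose densities are bounded uniformly in $a$ and $h$.

Since $|(\phi_a|\phi_b)|=e^{-|a-b|^2/(4h)}$, Schur's lemma shows that
\begin{equation}\label{int.4}
\Big\|\sum c_ae_a\Big\|\le C\|c\|_{\ell^2},\qquad\hbox{hence}\quad\|Q_\alpha\|=\cO(1).
\end{equation}
Up to $\cO(h^\infty)$, passing from $P$ to $P_\alpha$ amounts to adding the random function $2^nh^L\sum\alpha_ae^{-|\rho-a|^2/h}$ to the Weyl symbol $p$. This function is $\cO(h^{L-k/2})$ in $C^k$.

The operator $P_\alpha$ is self-adjoint and equal to $-h^2\Delta$ outside a ball, so its resonances are well defined \cite{SjZw1,DyZw}. Let $N_\alpha(R,h)$ be the number of them in the open disc $D(E,Rh)$, counted with multiplicity. Our main result is the following.

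\begin{theo}\label{int1}
Let $n=2$. Assume that $K$ is hyperbolic, that the flow on $K$ is topologically transitive, and that $K$ is not a single closed orbit, so that $\nu>0$. Let $L\ge2$ and $0<\epsilon<\nu$. Then there exists $R_0$ such that for every $R\ge R_0$ and all sufficiently small $h>0$, we have
\begin{equation}\label{int.5}
h^{-\nu+\epsilon}\le N_\alpha(R,h)\le h^{-\nu-\epsilon}
\end{equation}
with probability $\ge1-\exp(-h^{-\nu+\epsilon})$.
\end{theo}

By the Borel--Cantelli lemma, along any sequence $0<h_k\le1/k$ we have almost surely
$$\lim_{R\to\infty}\liminf_{k\to\infty}\frac{\ln N_\alpha(R,h_k)}{\ln(1/h_k)}
=\lim_{R\to\infty}\limsup_{k\to\infty}\frac{\ln N_\alpha(R,h_k)}{\ln(1/h_k)}=\nu .$$

The two inequalities will be proved in every dimension. For $\mu>0$, consider the following property.

\begin{quote}
$({\rm S}_\mu)$ There is a constant $C$ such that for every small $\eta>0$, the set $K$ contains at least $\eta^{-2\mu}$ closed orbits with minimal periods $\ge C^{-1}\ln(1/\eta)$, whose union $O_\eta$ satisfies
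\begin{equation}\label{int.6}
\rho,\rho'\in O_\eta,\ |\rho-\rho'|\le\eta\ \Longrightarrow\ \rho'=\Phi^s\rho\hbox{ with }|s|\le C\eta.
\end{equation}
\end{quote}

\begin{theo}\label{int2}
Assume $({\rm S}_\mu)$, and let $0<\mu'<\mu$, $L\ge2$. Then there exists $R$ such that for small $h$ we have $N_\alpha(R,h)\ge h^{-\mu'}$ with probability $\ge1-\exp(-h^{-\mu'})$.
\end{theo}

\begin{theo}\label{int3}
Assume that $K$ is hyperbolic, and let $\epsilon,R>0$, $L\ge2$. Then for small $h$ we have $N_\alpha(R,h)\le h^{-\nu-\epsilon}$ for all $\alpha\in[-1,1]^{\Lambda_h}$.
\end{theo}

\begin{remark}
Theorem \ref{int1} determines the exponent for generic operators in the same sense as in \cite{HaSj,Sj2}, that is, with a perturbation which depends on $h$. It does not prove the conjecture for $P$ itself. It also does not give the order $h^{-\nu}$ up to constants, and $R_0$ depends on $\epsilon$ and $L$. The operator $Q_\alpha$ is multiplicative on the FBI transform side, but it is not a potential.
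\end{remark}

The lower bound follows the scheme of \cite{Sj2}. One bounds a determinant from above for all admissible perturbations, and constructs a special perturbation for which the singular values of a finite effective matrix are under control. Analyticity in $\alpha$ transfers this information to random perturbations, at the price of a power of $\delta$ for each row of the matrix. In \cite{Sj2} that price is negligible compared with the Weyl term. Here it is not, and we compensate for it dynamically. We perturb only at points which lie on well separated closed orbits, at times $T\asymp\ln(1/h)$ from each other. The effective matrix is then close to a weighted permutation matrix, whose entries contain factors like $e^{iTz/h}$. These change by a power of $h$ when $\Im z$ changes by $\cO(h)$. The mechanism is reminiscent of the instability of long Jordan blocks \cite{DaHa}.

Sections \ref{co} and \ref{dy} contain preparations on coherent states and on the flow. The effective matrix is studied in Section \ref{ma}. Theorem \ref{int2} is proved in Section \ref{lo}, and Theorems \ref{int3} and \ref{int1} in Section \ref{en}. We always write $z=E+h\zeta$ and $U(t)=e^{-itP/h}$.

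\section{Coherent states}\label{co}

The first result goes back to Hepp \cite{He} and Combescure--Robert \cite{CoRo}. We include the short proof in order to keep track of the time dependence.

Let $g_v(y)$, $v\in\R^{2n}$, be the coherent states for $h=1$, and define unitary operators
$$W_\rho u(x)=h^{-n/4}e^{i(x-x_\rho/2)\cdot\xi_\rho/h}\,u\big((x-x_\rho)/\sqrt h\big).$$
Then $W_\rho g_v=\phi_{\rho+\sqrt hv}$ up to a factor of modulus 1, and
\begin{equation}\label{co.1}
W_\rho^*PW_\rho=p(\rho)+\sqrt h\,\ell_\rho(y,D_y)+h\big(D_y^2+V_\rho(y)\big).
\end{equation}
Here $\ell_\rho=dp(\rho)$ and $V_\rho(y)=h^{-1}\big(V(x_\rho+\sqrt hy)-V(x_\rho)-\sqrt h\,V'(x_\rho)\cdot y\big)$. If $F$ is a symplectic matrix, $\widehat F$ denotes an associated unitary metaplectic operator.

\begin{prop}\label{co1}
There is a constant $C_0>0$, depending only on $V$, such that the following holds uniformly for $t\ge0$, $\rho,\rho',w'\in\R^{2n}$, and $v,w$ in a bounded set. The matrix $F_t=d\Phi^t(\rho)$ satisfies $\|F_t\|\le e^{C_0t}$. For some $c$ with $|c|=1$, we have in $L^2$
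\begin{equation}\label{co.2}
U(t)W_\rho g_v=c\,W_{\Phi^t\rho}\big(\widehat F_tg_v+\cO(\sqrt h\,e^{3C_0t})\big).
\end{equation}
For every $N$,
\begin{align}
|(U(t)\phi_{\rho+\sqrt hv}|\phi_{\rho'+\sqrt hw})|&\le C_N\big(1+e^{-C_0t}h^{-1/2}|\rho'-\Phi^t\rho|\big)^{-N},\label{co.3}\\
|(\widehat F_tg_v|g_{w'})|&\le C_N(1+e^{-C_0t}|w'|)^{-N}.\label{co.4}
\end{align}
\end{prop}

\begin{proof}
The bound on $F_t$ holds since $p''$ is bounded. By \eqref{co.1} and Hamilton's equations, $U(t)W_\rho g_v=cW_{\Phi^t\rho}u(t)$, where
$$i\partial_tu=H(t)u,\qquad H(t)=D_y^2+V_{\Phi^t\rho}(y),\qquad u(0)=g_v.$$
We have $[H,y_j]=-2iD_{y_j}$ and $[H,D_{y_j}]=i\sum_kb_{jk}(t,y)y_k$, where the $b_{jk}$ and all their $y$-derivatives are uniformly bounded.

Let $m_N(t)$ be the maximum of $\|Xu(t)\|$, when $X$ runs through the products of $N$ factors taken among the $y_j$ and $D_{y_j}$. For such $X$,
$$\|[H,X]u\|\le C_0Nm_N+C_N\sum_{M<N}m_M.$$
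Duhamel's formula, Gronwall's lemma and induction give $m_N(t)\le C_Ne^{C_0Nt}$. Now $g_{w'}$ is a joint eigenfunction of the $y_j+iD_{y_j}$, and the vector of eigenvalues has length $|w'|$. Hence
$$|(u(t)|g_{w'})|\le\min\big(1,\,C_Ne^{C_0Nt}|w'|^{-N}\big),$$
which gives \eqref{co.3}.

The same argument applies when $V_{\Phi^t\rho}$ is replaced by its quadratic Taylor polynomial at $0$. The solution is then $\widehat F_tg_v$, and we get \eqref{co.4}. The two potentials differ by $\cO(\sqrt h|y|^3)$, so Duhamel's formula gives \eqref{co.2}.
\end{proof}

We also need a lower bound for a Gaussian integral.

\begin{prop}\label{co2}
Let $\ell$ be a real linear form on $\R^{2n}$ with $|\ell|\asymp1$, and let $F$ be symplectic. Then
$$I(v,w):=\int_\R(\widehat Fg_v|e^{is\ell(y,D_y)}g_w)\,ds$$
satisfies $|I(v,w)|\ge C^{-1}\|F\|^{-2n}e^{-(|v|^2+|w|^2)/2}$.
\end{prop}

\begin{proof}
The metaplectic operators of orthogonal symplectic matrices permute the $g_w$ up to phases. We may therefore assume that $\ell=|\ell|y_1$. Writing $y=(y_1,y')$, we get
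\begin{equation}\label{co.5}
I(v,w)=\frac{2\pi}{|\ell|}\int(\widehat Fg_v)(0,y')\,\overline{g_w(0,y')}\,dy'.
\end{equation}
We have $\widehat Fg_0=c\,e^{iZy\cdot y/2}$, where $Z=X+iY$ is symmetric, $Y>0$, $|c|=\pi^{-n/4}(\det Y)^{1/4}$, and
$$FF^{\rm t}=\begin{pmatrix}Y^{-1}&Y^{-1}X\\XY^{-1}&Y+XY^{-1}X\end{pmatrix}.$$
Thus $X$, $Y$ and $Y^{-1}$ have norm $\le\|F\|^2$. If $Z'$ is the $y'$-block of $Z$, then
$$|I(0,0)|\asymp(\det Y)^{1/4}|\det(1-iZ')|^{-1/2}\ge C^{-1}\|F\|^{-2n}.$$

The function $\widehat Fg_v$ is the phase space translate of $\widehat Fg_0$ by $Fv$. So \eqref{co.5} is a Gaussian integral, and
$$I(v,w)=I(0,0)\exp\big(q(v,w)-(|v|^2+|w|^2)/4\big)$$
with a complex valued quadratic form $q$. Identify $(x,\xi)$ with $x+i\xi$. Then $e^{|v|^2/4}g_v$ is holomorphic in $v$, so $q$ is holomorphic in $(v,\overline w)$, and $q(iv,-iw)=-q(v,w)$.

By \eqref{co.5}, $I$ is a bounded function of $(v,w)$. Hence $\Re q\le(|v|^2+|w|^2)/4$, and the symmetry gives $\Re q\ge-(|v|^2+|w|^2)/4$.
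\end{proof}

\section{Closed orbits and pseudo-orbits}\label{dy}

In this section $K$ is hyperbolic. It contains every bounded orbit in $p^{-1}(E)$, so it is locally maximal there. We use the following classical results.

\medskip\noindent
(A) {\it Expansiveness} \cite{Bo1,BoWa}. For every $s_0>0$ there exists $c_0>0$ with the following property. If $\rho,\rho'\in K$ and $|\Phi^t\rho-\Phi^{s(t)}\rho'|\le c_0$ for all $t\in\R$, where $s$ is continuous and $s(0)=0$, then $\rho'=\Phi^{s'}\rho$ with $|s'|\le s_0$. Also, the number of closed orbits in $K$ of period $\le T$ is $\cO(e^{CT})$.

\medskip\noindent
(B) {\it Lipschitz shadowing} \cite[Section 1.5]{Pi}. Let $c:\R\to p^{-1}(E)$ take its values in a sufficiently small neighborhood of $K$, and assume that $|\Phi^tc(t')-c(t'+t)|\le d$ for all $t'$ and $|t|\le1$, with $d$ small. Then there exist $\rho'\in p^{-1}(E)$ and a reparametrization $s(t)$, such that $|c(t)-\Phi^{s(t)}\rho'|\le Cd$ and $|s(t)-t|\le Cd|t|$ for all $t$.

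\medskip\noindent
(C) {\it Dimension and closed orbits.} Make the assumptions of Theorem \ref{int1}, and put $J_\rho(t)=\|d\Phi^t|_{E_\rho^u}\|$. For a closed orbit $\gamma$ of minimal period $T_\gamma$, put $J_\gamma=J_\rho(T_\gamma)$, $\rho\in\gamma$. By \cite{PeSa} and the invariance of the symplectic form, $\nu$ is the value of $s$ for which the pressure of $-s\,\partial_t\ln J_\rho(t)|_{t=0}$ vanishes. In Bowen's boundedly finite-to-one symbolic coding \cite{Bo2}, $\nu$ is therefore the entropy of the suspension flow whose closed orbits have lengths $\ln J$. The prime orbit theorem \cite{PaPo} then gives
\begin{equation}\label{dy.1}
\#\{\gamma\subset K;\ J_\gamma\le X\}\ge X^{\nu-o(1)},\qquad X\to\infty.
\end{equation}

The next result is a quantitative form of Bowen's separation argument for closed orbits \cite{Bo1}.

\begin{prop}\label{dy1}
Under the assumptions of Theorem \ref{int1}, the property $({\rm S}_\mu)$ holds for every $0<\mu<\nu$.
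\end{prop}

\begin{proof}
Let $c>0$ be small and put $X=(c/\eta)^2$. The orbits in \eqref{dy.1} have periods $\cO(\ln X)$, by \eqref{int.2}. By (A), those with period $\le C^{-1}\ln X$ form a negligible proportion if $C$ is large. By the pigeonhole principle, for small $\eta$ we can choose at least $\eta^{-2\mu}$ of the remaining ones with minimal periods in one interval of length $c$.

Let $\rho\in\gamma$ and $\rho'\in\gamma'$ lie on orbits of this family, possibly the same, with $|\rho-\rho'|\le\eta$. Write $J=J_\rho$ and choose $t_+\in[0,T_\gamma]$ with $J(t_+)=J_\gamma^{1/2}\le c/\eta$. Since $E^u$ is a line, we have for $0\le i\le j$
$$\|d\Phi^{j-i}(\Phi^i\rho)|_{Tp^{-1}(E)}\|\le CJ(j)/J(i),\qquad\sum_{i<j}J(i)\le CJ(j).$$

Let $w_j$ represent $\Phi^j\rho'$ in the exponential chart of $p^{-1}(E)$ at $\Phi^j\rho$. As long as the $w_i$ are small, $w_{i+1}=d\Phi^1w_i+\cO(|w_i|^2)$, and so
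$$|w_j|\le CJ(j)\Big(|w_0|+\sum_{i<j}|w_i|^2/J(i)\Big).$$
If $c$ is small, induction gives $|w_j|\le C'\eta J(j)$ for $j\le t_+$. Hence $|\Phi^t\rho-\Phi^t\rho'|=\cO(c)$ for $0\le t\le t_+$.

By periodicity, the expansion of $E^u$ between the times $t_+-T_\gamma$ and $0$ is $J_\gamma/J(t_+)=J_\gamma^{1/2}$. Since the flow is symplectic, the expansion of $E^s$ from time $0$ back to time $t_+-T_\gamma$ is of the same order. The same argument therefore applies on $[t_+-T_\gamma,0]$.

Put $s(t)=tT_{\gamma'}/T_\gamma$. We get $|\Phi^t\rho-\Phi^{s(t)}\rho'|=\cO(c)$ on an interval of length $T_\gamma$, and hence on $\R$ by periodicity. For small $c$, (A) gives $\rho'=\Phi^{s'}\rho$ with $s'$ small. Since $H_p\ne0$, we then have $|s'|\le C\eta$.
\end{proof}

For the upper bound we need the following estimate, valid in every dimension. Put $d(\rho)={\rm dist}(\rho,K)$.

\begin{prop}\label{dy2}
For every compact set $\cB'\subset\R^{2n}$ there exist $T_1,C>0$ such that
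\begin{equation}\label{dy.2}
d(\rho)\le\tfrac12\max_{|t|\le T_1}d(\Phi^t\rho)+C|p(\rho)-E|,\qquad\rho\in\cB'.
\end{equation}
\end{prop}

\begin{proof}
Since $dp\ne0$ on $p^{-1}(E)$, it is enough to treat $\rho$ in a compact subset of $p^{-1}(E)$. Let $D$ be the maximum in \eqref{dy.2}.

First let $d(\rho)$ be small, and suppose that $D<2d(\rho)$. Extend the segment $\Phi^t\rho$, $|t|\le T_1$, at both ends by half-orbits in $K$ which start within distance $D$ of its endpoints. By (B) there is a point $\rho'$ with bounded orbit, hence in $K$, such that
$$|\Phi^t\rho-\Phi^t\rho'|\le C(1+|t|)D,\qquad|t|\le T_1.$$
Here $C$ does not depend on $T_1\ge2$.

Write $\rho$ as $w^0+w^u+w^s$ in the exponential chart at $\rho'$, according to the hyperbolic splitting. Linearizing at $t=\pm T_1$ and using \eqref{int.2}, we get
$$|w^u|+|w^s|\le CT_1e^{-T_1/C}D+\cO_{T_1}(D^2).$$
Moving $\rho'$ along its orbit shows that $d(\rho)\le C(|w^u|+|w^s|+D^2)$. If we take first $T_1$ large and then $d(\rho)$ small, we obtain $d(\rho)\le D/2$, a contradiction.

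This proves \eqref{dy.2} in an open neighborhood of $K$. The remaining points form a compact set and have unbounded orbits, so \eqref{dy.2} holds for them after increasing $T_1$.
\end{proof}

\section{The effective matrix}\label{ma}

In this section and the next one, we assume $({\rm S}_\mu)$ and fix $0<\mu'<\mu$. Choose $0<\epsilon\le1/16$ with $\mu(1-2\epsilon)\ge\mu'+\epsilon$. Put
\begin{equation}\label{ma.1}
\eta=h^{\frac12-\epsilon},\qquad T_*=\frac{\epsilon}{2C_0}\ln\frac1h,\qquad T=\frac1{10\tau}\ln\frac1h.
\end{equation}
Here $\tau\ge\max(1,2C_0/\epsilon,16nC_0)$ is a constant, so large that the minimal periods in $({\rm S}_\mu)$ are $\ge2T$. Notice that
$$e^{C_0T_*}=h^{-\epsilon/2},\qquad e^{-\tau T_*}\le h,\qquad e^{-\tau T}=h^{1/10},\qquad T\le T_*/10.$$

On each orbit $\gamma\subset O_\eta$, place $[T_\gamma/T]\ge2$ points, equally spaced in time. Call all these points $\rho_1,\dots,\rho_m$. There is a permutation $\pi$ such that
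$$\rho_{\pi(k)}=\Phi^{t_k}\rho_k,\qquad T\le t_k\le\tfrac32T,$$
where $t_k$ is constant on each cycle of $\pi$.

By \eqref{int.6}, the $\rho_j$ are at mutual distances $>\eta$. For small $h$ we can therefore choose distinct $a_j\in\Lambda_h$ with $a_j=\rho_j+\sqrt hv_j$, $v_j=\cO(1)$. We have
\begin{equation}\label{ma.2}
h^{-\mu'-\epsilon}\le m\le Ch^{-n}.
\end{equation}

For $\Im z>0$, let $G_\alpha(z)$ be the $m\times m$ matrix with entries $((P_\alpha-z)^{-1}e_{a_k}|e_{a_j})$. Let $G^0(z)$ be the diagonal matrix with entries
$$\frac ih\int_0^1e^{itz/h}(U(t)\phi_{a_j}|\phi_{a_j})\,dt.$$
It is an entire function of $z$, and it is $\cO(1/h)$ when $\zeta$ is bounded.

\begin{prop}\label{ma1}
For small $h$ and all $\alpha\in[-1,1]^{\Lambda_h}$, the singular values of $G_\alpha(z)-G^0(z)$ are
\begin{itemize}
\item all $\ge h^{-3/10}$, when $\zeta=i\tau$;
\item all $\le h^{-1/5}$, when $|\zeta-5i\tau|\le\tau$.
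\end{itemize}
\end{prop}

\begin{proof}
Let $\zeta$ be bounded, with $\Im\zeta\ge\tau$. By self-adjointness,
$$(P_\alpha-z)^{-1}=(P-z)^{-1}+\cO(h^{L-2})=\frac ih\int_0^{T_*}e^{itz/h}U(t)\,dt+\cO(1).$$
Use \eqref{int.4} and the fact that $e_a=\phi_a+\cO(h^\infty)$. Up to a matrix of norm $\cO(1)$, the entries of $G_\alpha$ are then
\begin{equation}\label{ma.3}
\frac ih\int_0^{T_*}e^{itz/h}(U(t)\phi_{a_k}|\phi_{a_j})\,dt.
\end{equation}

By \eqref{co.3}, the integrand is $\cO(h^\infty)$ unless $|\rho_j-\Phi^t\rho_k|\le\eta$. In the latter case, \eqref{int.6} shows that $j=\pi^l(k)$ and $|t-lt_k|\le C\eta$ for some integer $l\ge0$. The contribution from $l=0$ is $G^0+\cO(h^\infty)$. Therefore
\begin{equation}\label{ma.4}
G_\alpha-G^0=\sum_{l\ge1}M_l+\cO(1).
\end{equation}
Here $M_l$ has non-zero entries only at the positions $(\pi^l(k),k)$. They are given by the part of \eqref{ma.3} where $|t-lt_k|\le C\eta$.

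On that interval, $|\rho_j-\Phi^t\rho_k|\asymp|t-lt_k|$. So \eqref{co.3} with $N=2$ gives
\begin{equation}\label{ma.5}
\|M_l\|\le Ch^{-1/2}e^{-(\Im\zeta-C_0)lT}.
\end{equation}
Since $C_0\le\tau/32$, the norm of \eqref{ma.4} is $\cO(h^{-0.11})$ when $\Im\zeta\ge4\tau$. This proves the second statement.

Now let $\zeta=i\tau$ and $j=\pi(k)$. In the corresponding entry of $M_1$, put $t=t_k+\sqrt hs$, $|s|\le Ch^{-\epsilon}$. The modulus of the entry becomes
$$h^{-1/2}e^{-\tau t_k}\Big|\int_{|s|\le Ch^{-\epsilon}}e^{-\sqrt h\tau s}\big(U(t_k)\phi_{a_k}\big|e^{is(P-E)/\sqrt h}\phi_{a_j}\big)\,ds\Big|.$$
Since $p(\rho_j)=E$, \eqref{co.1} and Duhamel's formula give
$$e^{is(P-E)/\sqrt h}W_{\rho_j}g_{v_j}=W_{\rho_j}\big(e^{is\ell_{\rho_j}(y,D_y)}g_{v_j}+\cO(\sqrt h\langle s\rangle^3)\big).$$

Insert this and \eqref{co.2}, and replace $e^{-\sqrt h\tau s}$ by 1. The resulting error in the integral is $\cO(h^{1/2-4\epsilon})=\cO(h^{1/4})$. By \eqref{co.4}, we can then extend the integration to $\R$ with an error $\cO(h^\infty)$. Up to a factor of modulus 1, we obtain the integral $I(v_k,v_j)$ of Proposition \ref{co2}, with $F=d\Phi^{t_k}(\rho_k)$. It satisfies
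$$|I(v_k,v_j)|\ge C^{-1}e^{-2nC_0t_k}\ge C^{-1}h^{3/160}\gg h^{1/4}.$$

Also $e^{-\tau t_k}\ge h^{3/20}$. Hence $M_1$ is a weighted permutation matrix whose weights all have modulus $\ge h^{-0.33}$. By \eqref{ma.5}, the sum of the other terms in \eqref{ma.4} has norm $\cO(h^{-0.31})$. The first statement follows.
\end{proof}

\section{Determinants and the lower bound}\label{lo}

We first recall complex scaling; see \cite{SjZw1} and \cite[Section 4.5]{DyZw}. Let $B(0,r_0)$ contain the supports of $V$ and $\chi$. Scaling by a small fixed angle outside a larger ball gives an elliptic operator $P_\theta$. Its principal symbol satisfies $\Im p_\theta\le0$, and $|p_\theta-E|\ge\langle\xi\rangle^2/C$ outside a compact set.

Near $E$, the resonances of $P_\alpha$ coincide, with multiplicities, with the eigenvalues of $P_\theta+\delta Q_\alpha$. They lie in $\Im z\le0$. For $\Im z>0$,
\begin{equation}\label{lo.1}
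\chi(P_\theta+\delta Q_\alpha-z)^{-1}\chi=\chi(P_\alpha-z)^{-1}\chi.
\end{equation}

As in \cite{HaSj,Sj2}, we introduce a relative determinant. Let $0\le a\in C_0^\infty(\R^{2n})$ be equal to 1 near $p_\theta^{-1}(E)$, and put $\widetilde P=P_\theta-i\,{\rm Op}_h(a)$. There is a fixed $\epsilon_0>0$ such that $\widetilde P-z$ is elliptic, with uniformly bounded inverse, for $|z-E|\le2\epsilon_0$ and small $h$. The function
$$f_\alpha(z)=\det\big((\widetilde P-z)^{-1}(P_\theta+\delta Q_\alpha-z)\big)$$
is holomorphic in this disc, and its zeros are the resonances of $P_\alpha$. It is affine in each variable $\alpha_a$, since that variable multiplies an operator of rank one.

\begin{prop}\label{lo1}
Uniformly for $\alpha\in[-1,1]^{\Lambda_h}$, we have $\ln|f_\alpha|\le Ch^{-n}$ in $D(E,2\epsilon_0)$, and $\ln|f_\alpha(E+ih)|\ge-Ch^{-n-1}$.
\end{prop}

\begin{proof}
The trace norms of ${\rm Op}_h(a)$ and $Q_\alpha$ are $\cO(h^{-n})$, which gives the upper bound. At $z=E+i\epsilon_0$, the operator $P_\theta-z$ is elliptic, so $P_\theta+\delta Q_\alpha-z$ has a uniformly bounded inverse. The same upper bound thus holds for $1/f_\alpha$ at this point. Finally, $Ch^{-n}-\ln|f_\alpha|$ is positive and harmonic in $D(E+i\epsilon_0,\epsilon_0)$, and we apply Harnack's inequality.
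\end{proof}

The Jensen type argument in the $\alpha$-variables of \cite{Sj2} takes a simple form for multi-affine functions. See \cite{BPZ} for a similar estimate.

\begin{prop}\label{lo2}
Let $H(\beta)=\sum_{S\subset\{1,\dots,m\}}c_S\prod_{j\in S}\beta_j$, with $c_S\in\C$. If $|H|\le M$ on a set $\cA\subset[-2,2]^m$ of positive measure, then $|c_S|\le C^mM({\rm vol}\,\cA)^{-2}$ for every $S$, where $C$ is an absolute constant.
\end{prop}

\begin{proof}
For $b_0,b_1\in\C$ we have $\int_{-2}^2|b_0+b_1t|^{-1/2}dt\le C\max(|b_0|,|b_1|)^{-1/2}$. Integrate in one variable at a time, keeping the coefficient of $\beta_j$ if $j\in S$ and the constant term otherwise. This gives
$$M^{-1/2}\,{\rm vol}\,\cA\le\int_{[-2,2]^m}|H|^{-1/2}d\beta\le C^m|c_S|^{-1/2},$$
and the result follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{int2}]
We regard all functions of $z$ as functions of $\zeta$. Put
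$$\Delta_r=\{\zeta;\ |\zeta-5i\tau|\le r\},\qquad r_1=4^{20(L+1)}\tau.$$
The constant $R\ge100r_1$ will be chosen below, independently of $h$ and $\alpha$.

Fix all the $\alpha_a$ except $\alpha_{a_1},\dots,\alpha_{a_m}$. Let $\cA\subset[-1,1]^m$ be the closed set of values of these $m$ variables for which $N_\alpha(R,h)\le h^{-\mu'}$. By independence and \eqref{ma.2}, it suffices to show that $\cA$ has probability $\le e^{-m}$ for small $h$, uniformly with respect to the fixed variables.

Suppose that the probability is larger. Since the densities are bounded,
\begin{equation}\label{lo.2}
{\rm vol}\,\cA\ge C^{-m}.
\end{equation}
Choose $\alpha^0\in\cA$, and write $\beta=\alpha-\alpha^0\in[-2,2]^m$ and $G=G_{\alpha^0}$. By \eqref{lo.1},
\begin{equation}\label{lo.3}
f_\alpha/f_{\alpha^0}=\det\big(1+\delta\,{\rm diag}(\beta)\,G\big),\qquad\Im\zeta>0.
\end{equation}

\medskip\noindent
{\it Step 1: determinants with few zeros have comparable size.}
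For $\alpha\in\cA$, write $f_\alpha=b_\alpha e^{k_\alpha}$ in $|\zeta|<R$. Here $b_\alpha$ is the Blaschke product of that disc formed with the zeros of $f_\alpha$, and $k_\alpha$ is holomorphic. By \eqref{ma.2}, $b_\alpha$ has at most $h^\epsilon m$ factors. Its zeros lie in $\Im\zeta\le0$, so
\begin{equation}\label{lo.4}
-C_Rh^\epsilon m\le\ln|b_\alpha|\le0\quad\hbox{on }\Delta_{4\tau}.
\end{equation}

Proposition \ref{lo1} and the maximum principle give $\Re k_\alpha\le Ch^{-n}$ in $|\zeta|<R$, and $\Re k_\alpha(i)\ge-Ch^{-n-1}$. By Harnack's inequality, the harmonic function $u=\Re(k_\alpha-k_{\alpha^0})$ is $\cO(h^{-n-1})$ on $\Delta_{R/4}$.

On $\Delta_\tau$ we have $\|\delta G\|=\cO(h)$, so the logarithm of the modulus of \eqref{lo.3} is $\cO(hm)$. With \eqref{lo.4}, this gives $|u|\le C_Rh^\epsilon m$ on $\Delta_\tau$.

By the Borel--Carath\'eodory inequality, the holomorphic function which has real part $u$ and is real at $5i\tau$ satisfies the same two bounds, on $\Delta_{R/8}$ and $\Delta_{\tau/2}$ respectively. The three circles theorem gives
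$$|u|\le C_R(h^\epsilon m)^{1-\sigma}h^{-(n+1)\sigma}\ \hbox{ on }\Delta_{r_1},\qquad\sigma=\frac{\ln(2r_1/\tau)}{\ln(R/(4\tau))}.$$
We now fix $R$ so large that $(n+1)\sigma<\epsilon(1-\sigma)$. Then $|u|\le m$ on $\Delta_{r_1}$ for small $h$, and hence
\begin{equation}\label{lo.5}
|f_\alpha e^{-k_{\alpha^0}}|\le e^m\quad\hbox{on }\Delta_{r_1},\quad\hbox{for all }\alpha\in\cA.
\end{equation}

\medskip\noindent
{\it Step 2: bounds for the principal minors.}
The function $f_\alpha e^{-k_{\alpha^0}}$ is multi-affine in $\beta$, with coefficients $c_S(\zeta)$ which are holomorphic in $|\zeta|<R$. By \eqref{lo.2}, \eqref{lo.5} and Proposition \ref{lo2}, we have $|c_S|\le C^m$ on $\Delta_{r_1}$. By \eqref{lo.3},
$$c_S=b_{\alpha^0}\,\delta^{\#S}\det(G_{jk})_{j,k\in S},\qquad\Im\zeta>0.$$

Consider the holomorphic function
$$\Psi(\zeta)=\sum_S\delta^{-\#S}c_S(\zeta)\prod_{j\notin S}\big(-G^0_{jj}(\zeta)\big),\qquad|\zeta|<R.$$
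For $\Im\zeta>0$ it is equal to $b_{\alpha^0}\det(G-G^0)$. Since $|G^0_{jj}|\le C_R/h\le h^{-L}$, we have for small $h$
\begin{equation}\label{lo.6}
|\Psi|\le(2C)^mh^{-Lm}\le h^{-(L+1)m}\quad\hbox{on }\Delta_{r_1}.
\end{equation}

\medskip\noindent
{\it Step 3: the contradiction.}
Proposition \ref{ma1} and \eqref{lo.4} give
$$|\Psi|\le h^{-m/5}\ \hbox{ on }\Delta_\tau,\qquad|\Psi(i\tau)|\ge e^{-m}h^{-3m/10}.$$
The point $i\tau$ lies on the boundary of $\Delta_{4\tau}$. Apply the three circles theorem with the radii $\tau$, $4\tau$, $r_1$, use \eqref{lo.6}, and divide the logarithms by $m\ln(1/h)$. We get
$$\frac3{10}-\frac1{\ln(1/h)}\le\frac15+(L+1)\frac{\ln4}{\ln(r_1/\tau)}=\frac14.$$
This is impossible for small $h$.
\end{proof}

\section{The upper bound and end of the proof}\label{en}

The symbol of $\delta Q_\alpha$ varies on the scale $\sqrt h$, so we cannot simply quote \cite{SjZw2}. Since we accept a loss of $h^{-\epsilon}$, a direct proof of Theorem \ref{int3} is possible. It uses a standard gluing parametrix (cf.\ \cite{DaVa}), and a count of states in the spirit of \cite{SjZw2,DaDy,DyGa}.

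We fix a small $\epsilon>0$ and put $\eta=h^{1/2-\epsilon}$. All estimates are uniform for $\alpha\in[-1,1]^{\Lambda_h}$ and $|\zeta|\le3R+3$, and the constants may depend on $R$.

\paragraph{A parametrix.}
Let ${\cal H}=L^2(B(0,r_0+1))$. Choose $\chi_0\in C_0^\infty(B(0,r_0+\frac13))$ equal to 1 near $\overline{B(0,r_0)}$, and $\chi_1\in C_0^\infty(B(0,r_0+1);[0,1])$ equal to 1 on $B(0,r_0+\frac23)$. Let $\psi\in C_0^\infty(]E/2,2E[;[0,1])$ be equal to 1 near $E$.

Take $T_0\ge1$ with $\sqrt E\,T_0>r_0+1$. A point with $|x|\ge r_0$ and $x\cdot\xi\le0$ has a free backward trajectory. Hence the following holds for trajectories with energy in $\supp\psi$ which start over $\overline{B(0,r_0+1)}$:
\begin{equation}\label{en.1}
t\ge T_0,\ |x(t)|\ge r_0\ \Longrightarrow\ x(t)\cdot\xi(t)>0.
\end{equation}
Let $\chi_2\in C_0^\infty(\R^n)$ be equal to 1 near all the positions of these trajectories for $0\le t\le2T_0$.

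Let $\vartheta$ be smooth and decreasing, equal to 1 for $t\le T_0$ and to 0 for $t\ge2T_0$. Put
\begin{align*}
A(z)&=(1-\psi(P))(P-z)^{-1}+\frac ih\int_0^\infty\vartheta(t)e^{itz/h}U(t)\psi(P)\,dt,\\
B(z)&=-\int\vartheta'(t)e^{itz/h}U(t)\psi(P)\,dt.
\end{align*}
These operators are holomorphic near $z=E$, and
$$(P-z)A=1-B,\qquad\|A\|=\cO(1/h),\qquad\|B\|=\cO(1).$$

Let $R_{\rm out}(z)$ be the outgoing resolvent of $-h^2\Delta$. On ${\cal H}$, put
$$W=\chi_2B-[P,\chi_2]A,\qquad{\cal R}=\chi_2A+(1-\chi_0)R_{\rm out}(1-\chi_1)W.$$
A direct computation gives $(P_\alpha-z){\cal R}=1-\cK$, where
\begin{equation}\label{en.2}
\cK=\cK_0+\cK_1+[P,\chi_0]R_{\rm out}(1-\chi_1)W,\quad\cK_0=\chi_1B,\quad\cK_1=-\delta Q_\alpha A.
\end{equation}

The last term in $\cK$ is $\cO(h^\infty)$ in trace norm. Indeed, Egorov's theorem and pseudolocality give $[P,\chi_2]A=\cO(h^\infty)$ on ${\cal H}$. By \eqref{en.1}, the range of $(1-\chi_1)\chi_2B$ on ${\cal H}$ is microlocalized to a compact set of points $(y,\xi)$ with $y\cdot\xi>0$. For $x\in\supp\chi_0$ and $y\in\supp(1-\chi_1)$, the kernel of $R_{\rm out}$ is $e^{i\sqrt E|x-y|/h}$ times a symbol. Since $y\cdot(\xi+\sqrt E(y-x)/|y-x|)>0$, non-stationary phase applies.

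Thus $\cK$ is a holomorphic family of trace class operators on ${\cal H}$, with
$$\|\cK\|=\cO(1),\qquad\|\cK\|_{\rm tr}=\cO(h^{-n}),\qquad\|\cK_1\|=\cO(h).$$
At $\zeta=i$ we have $\|\cK\|\le e^{-T_0}+\cO(h)\le1/2$.

The continued resolvent of $P_\alpha$ is ${\cal R}(1-\cK)^{-1}$ on ${\cal H}$. The multiplicity of a resonance is the rank of the residue of this family \cite[Section 4.2]{DyZw}. By the Gohberg--Sigal factorization \cite[Appendix C]{DyZw}, this rank is at most the order of vanishing of $\det(1-\cK)$. It is therefore at most the order of vanishing of $\det(1-\cK^l)$, for every $l\ge1$.

\begin{prop}\label{en1}
Let $k=[C_1\ln(1/h)]$, with $C_1$ large enough. For small $h$, the operator $\cK^{3k+2}$ is the sum of an operator of rank $\le h^{-\nu-(4n+5)\epsilon}$ and an operator of trace norm $\le1$.
\end{prop}

\begin{proof}
{\it Localization.}
Let $\cT u(\rho)=(2\pi h)^{-n/2}(u|\phi_\rho)$ be the FBI transform, which is an isometry. There is a fixed ball $\cB\subset\R^{2n}$ such that $(1-1_\cB)\cT\cK_i=\cO(h^\infty)$ for $i=0,1$. For $\rho,\rho'\in\cB$, we write
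\begin{itemize}
\item $\rho\to_1\rho'$ if $|\rho'-\Phi^t\rho|\le\eta$ for some $t\in[0,2T_0]$;
\item $\rho\to_0\rho'$ if this holds for some $t\in[T_0,2T_0]$, and $|p(\rho)-E|\le\eta$.
\end{itemize}

We claim that $(\cK_i\phi_\rho|\phi_{\rho'})=\cO(h^\infty)$ unless $\rho\to_i\rho'$. The operators $\chi_1$, $\psi(P)$ and $(1-\psi(P))(P-z)^{-1}$ are $h$-pseudodifferential, so their matrix elements between coherent states are $\cO((1+|\rho-\rho'|/\sqrt h)^{-N})$ for every $N$. The same holds for $Q_\alpha$, by \eqref{int.3}. Combining this with \eqref{co.3}, we get the condition on $\rho'-\Phi^t\rho$. The energy condition follows since $\|(P-p(\rho))^N\phi_\rho\|=\cO(h^{N/2})$, while $B$ is a uniformly rapidly decreasing function of $(P-E)/h$.

Let $\cL_i$ be the operator on $L^2(\cB)$ whose kernel is that of $\cT\cK_i\cT^*$, restricted to the set $\{\rho\to_i\rho'\}$. Then $\cL_i=1_\cB\cT\cK_i\cT^*1_\cB+\cO(h^\infty)$, so $\|\cL_0\|\le C$ and $\|\cL_1\|\le Ch$. Since $C^k$ is bounded by a fixed power of $1/h$, we have in trace norm
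\begin{equation}\label{en.3}
\cK^{3k+2}=\cT^*(\cL_0+\cL_1)^{3k}1_\cB\cT\cK^2+\cO(h^\infty).
\end{equation}

Expand $(\cL_0+\cL_1)^{3k}$ into words $\cL_{i_{3k}}\cdots\cL_{i_1}$. The words with more than $j_0$ factors $\cL_1$ have total norm $\le(2C)^{3k}h^{j_0}\le h^{n+1}$, if the constant $j_0$ is large enough, depending on $C_1$. There are at most $(3k+1)^{j_0}$ other words, and we consider one of them.

\medskip\noindent
{\it Long chains stay close to $K$.}
The kernel of the word is an integral over chains $\rho_0\to_{i_1}\rho_1\to_{i_2}\cdots\to_{i_{3k}}\rho_{3k}$ in $\cB$. Such a chain defines a broken trajectory in a fixed compact set $\cB'$, with jumps of size $\le\eta$. Let $T_1$ be given by Proposition \ref{dy2}.

All but $j_0$ of the pieces last for a time $\ge T_0$ and start at an energy within $\eta$ of $E$. So $p-E=\cO_{j_0}(\eta)$ along the broken trajectory, and there are $\cO_{j_0}(1)$ jumps in any time interval of length $2T_1$.

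Let $d(s)$ be the distance to $K$ at time $s$, where we take the largest value at a jump. At time distance $\ge T_1$ from both ends, \eqref{dy.2} gives
$$d(s)\le\tfrac12\sup_{|s'-s|\le T_1}d(s')+\cO_{j_0}(\eta).$$
For $k\le j\le2k$, the point $\rho_j$ is at time distance $\ge(k-j_0)T_0$ from both ends. By iteration,
$${\rm dist}(\rho_j,K)\le C\,2^{-(k-j_0)T_0/T_1}+\cO_{j_0}(\eta).$$
We take $C_1\ge T_1/T_0$, a condition which does not involve $j_0$. For small $h$, these points $\rho_j$ then belong to
$$Y=\{\rho;\ {\rm dist}(\rho,K)\le h^{1/2-2\epsilon}\}.$$
The word is therefore unchanged if we replace $\cL_0$ by $\cL_01_Y$ in the positions $k<j\le2k$.

\medskip\noindent
{\it Counting states.}
Since $H_p\ne0$ near $K$, \eqref{co.3} gives for $\rho\in Y$
$$\|B\phi_\rho\|^2\le C\int_0^{T_0}|(U(t)\phi_\rho|\phi_\rho)|\,dt\le C\sqrt h.$$
By the definition of $\nu$, we have ${\rm vol}\,Y\le Ch^{n-\nu-1/2-(4n+1)\epsilon}$. Hence
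$$\|\cL_01_Y\|_{\rm HS}^2\le(2\pi h)^{-n}\int_Y\|B\phi_\rho\|^2d\rho\le Ch^{-\nu-(4n+1)\epsilon}.$$
It follows that $\cL_01_Y=X+X'$, where $\|X'\|\le h^\epsilon$ and ${\rm rank}\,X\le Ch^{-\nu-(4n+3)\epsilon}$.

Our word contains at least $k-j_0$ factors $\cL_01_Y$. Replacing all of them by $X'$ changes it by an operator of rank $\le k\,{\rm rank}\,X$. The new word has norm $\le C^{3k}h^{\epsilon(k-j_0)}=\cO(h^\infty)$. We sum over the words and use \eqref{en.3}, together with $\|\cK^2\|_{\rm tr}=\cO(h^{-n})$. This gives the proposition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{int3}]
The norm of $\cK^{3k+2}$ is bounded by a fixed power of $1/h$. Proposition \ref{en1} and Weyl's inequality give
$$\ln|\det(1-\cK^{3k+2})|\le Ch^{-\nu-(4n+5)\epsilon}\ln\frac1h,\qquad|\zeta|\le3R+3.$$
At $\zeta=i$ we have $\|\cK^{3k+2}\|_{\rm tr}\le C2^{-3k}h^{-n}$. This tends to 0 if $C_1\ge n$, so the determinant tends to 1 at that point. Jensen's formula in the disc $|\zeta-i|\le2R+2$ now shows that
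$$N_\alpha(R,h)\le Ch^{-\nu-(4n+5)\epsilon}\ln\frac1h.$$
Since $\epsilon$ is arbitrary, the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{int1}]
By Proposition \ref{dy1}, we can apply Theorem \ref{int2} with $\mu=\nu-\epsilon/2$ and $\mu'=\nu-\epsilon$. This gives $R_0$, and the lower bound in \eqref{int.5} for $R=R_0$, with the stated probability. The lower bound persists for $R\ge R_0$, since $N_\alpha(R,h)$ increases with $R$. The upper bound is Theorem \ref{int3}.
\end{proof}

\end{document}
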